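# Subgroups of the fundamental groups of aspherical projective manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the subgroups of $\pi_1(X)$, where $X$ is a smooth complex projective variety with contractible universal cover. We prove that the fundamental group of every finite aspherical 2-complex occurs as such a subgroup. In particular, there is an aspherical projective manifold whose fundamental group is not residually finite, has unsolvable word problem and admits no coarse embedding in Hilbert space. The manifolds are triple covers of blown-up arithmetic ball quotients, branched along totally geodesic divisors.

## 0. Introduction

The subject of this paper is the fundamental group of an *aspherical* projective manifold, that is, of a smooth complex projective variety whose universal cover is contractible. Hodge theory strongly restricts the solvable quotients of the fundamental group of a compact Kähler manifold. Brudnyi and Onishchik [BO] made this explicit for triangular representations by describing them through harmonic forms. It is now known that a solvable Kähler group is virtually nilpotent [AN, De], and that an aspherical compact Kähler manifold with solvable fundamental group is finitely covered by a torus [BC]. Smooth manifolds behave very differently. By the reflection trick of Davis [Da], any group with a finite classifying space occurs inside the fundamental group of a closed aspherical manifold. One would like to know whether the Kähler condition rules out the wild groups obtained in this way.

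We show that it does not. Our main result, Theorem 2.2, says that *the fundamental group of any finite aspherical 2-complex embeds in the fundamental group of an aspherical projective manifold*. Thus Davis's embedding theorem holds in algebraic geometry for groups of geometric dimension two. It follows that an aspherical projective manifold may have a fundamental group which is not residually finite, has unsolvable word problem, and does not embed coarsely in Hilbert space.

There are two sections. The first one treats triple covers of the complex ball branched along hyperplanes that meet three at a time. We attach such a cover to a suitably realized 2-complex $K$ and show that it is aspherical, with fundamental group containing $\pi_1(K)$, whenever $K$ is aspherical.

Section 2 contains the construction of the manifolds. Proposition 2.1 realizes a fine triangulation of any finite aspherical 2-complex by hyperplanes defined over a number field. A congruence subgroup spreads this finite configuration over the whole ball. Theorem 2.1 says that the resulting triple cover is still aspherical and still contains the given group. Theorem 2.2 follows by passing to a compact quotient, and its consequences are collected in the last subsection.

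For smooth aspherical manifolds, the three properties listed above were obtained by Mess [Me], Weinberger (see [Da]) and Sapir [Sa], respectively. The first projective groups which are not residually finite are due to Toledo [To]. Hu and Wu [HW] recently found projective surfaces with infinite fundamental group and no finite covers. As far as we know, no aspherical example of either kind has been given; the groups in the main theorem of [HW] contain torsion. Llosa Isenrich and Tessera [LT] asked whether Kähler groups have solvable word problem, and our result gives a negative answer already for aspherical manifolds. The method of blowing up an arrangement and taking an abelian cover goes back to Hirzebruch [Hi], and the use of totally geodesic divisors in congruence covers follows [To]. The existence of the compact covers rests on a theorem of Stover and Toledo [ST].

## 1. Triple covers branched along hyperplanes of the ball

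**1.1.** Put $\omega=e^{2\pi i/3}$. Let $\mathbb B$ be the open unit ball of $\mathbb C^n$, with centre $o$. Let $V$ be the space of affine functions $f(z)=a-\sum\ell_jz_j$, with the Hermitian form
$$h(f,f)=|\ell|^2-|a|^2 .$$
For $z\in\mathbb B$ define $\hat z\in V$ by $f(z)=-h(f,\hat z)$. This identifies $\mathbb B$ with the set of negative lines in $V$. Hence $\mathrm U(h)$ acts on $\mathbb B$ by projective transformations. They are isometries of the complex hyperbolic metric $d$, normalized to have holomorphic curvature $-4$.

The functions of a subspace of $V$ have a common zero in $\mathbb B$ if and only if $h$ is positive definite on that subspace. A positive vector $f$ defines the *hyperplane* $H(f)=\{f=0\}\cap\mathbb B$. For vectors normalized to have norm $\pm1$,
$$\sinh d(z,H(f))=|h(f,\hat z)|,\qquad \cosh d(H(f),H(f'))=\max\{1,|h(f,f')|\}.\tag{1.1}$$

By a *chart* we mean the standard coordinates composed with an element of $\mathrm U(h)$. An open subset of $\mathbb B$ is called *convex* if it is convex in the Euclidean sense in some chart. Metric balls are ellipsoids, so they are convex in every chart.

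An *arrangement* is a locally finite set $\mathcal F$ of hyperplanes such that every point lies on 0, 1 or 3 of them, and in the last case the three meet in codimension 2. Its *flats* are its members and these codimension 2 intersections.

Blow up the flats of codimension 2. The strict transforms of the hyperplanes become disjoint. Let $W_{\mathcal F}$ be the cyclic triple cover of the blow-up in which every positive meridian has monodromy $1\in\mathbb Z/3$. It is unramified along the generic points of the exceptional divisors, and it is a complex manifold. We write $W_{\mathcal F}(\Omega)$ for the part lying over $\Omega\subset\mathbb B$. This part depends only on the hyperplanes meeting $\Omega$.

The fibre over a point of a codimension 2 flat is a triple cover of $\mathbb P^1$ branched at three points, hence an elliptic curve. Up to homotopy in $W_{\mathcal F}$ it does not depend on the point. We call it the *torus* of the flat.

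**Lemma 1.1.** *Let $\mathcal F$ be finite, and let $\emptyset\ne\Omega\subset\Omega'$ be convex in the same chart. If every flat meeting $\Omega'$ meets $\Omega$, then $W_{\mathcal F}(\Omega)\to W_{\mathcal F}(\Omega')$ is a homotopy equivalence.*

*Proof.* Count $\mathbb B$ as a flat. For each flat $\Phi$ meeting $\Omega'$ choose $y_\Phi\in\Phi\cap\Omega$. Let $O_\Phi$ be the complement in $\Omega'$ of the hyperplanes not containing $\Phi$. These sets cover $\Omega'$. Take a subordinate partition of unity $(\psi_\Phi)$ and consider the equation
$$\dot x=\sum\psi_\Phi(x)(y_\Phi-x).$$
Near a hyperplane $H(f)\in\mathcal F$ it gives $\dot f=-f$. Hence the vector field lifts to the blow-up and to the triple cover. A solution satisfies
$$x(t)\in e^{-t}x(0)+(1-e^{-t})\operatorname{conv}\{y_\Phi\}.$$
So the flow exists for $t\ge0$, preserves $\Omega$ and $\Omega'$, and moves every compact subset of $\Omega'$ into $\Omega$. The inclusion is therefore a weak equivalence of manifolds. ∎

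**Corollary.** *Suppose that the hyperplanes meeting a convex set $\Omega$ have a common point in $\Omega$. According as there are 0, 1 or 3 of them, $W_{\mathcal F}(\Omega)$ is homotopy equivalent to three points, to a point, or to the torus of their flat.*

*Proof.* By the lemma we may take for $\Omega$ a small ball about the common point. The space over it retracts by deformation to the central fibre. ∎

**1.2.** A *coloured complex* is a finite simplicial complex $K$ of dimension at most 2 with a map $c$ from its vertices to $\mathbb Z/3$ such that adjacent vertices have different colours. We write edges as $e=(u,v)$ with $c(v)=c(u)+1$. The edges of a triangle are denoted by $e_0,e_1,e_2$, where $e_j$ starts at colour $j$.

Define a cell complex $P(K)$ as follows.

- It has three vertices $b_j$, $j\in\mathbb Z/3$.
- For each edge $e$ of $K$ it has three edges $(e,j)$, running from $b_j$ to $b_{j+1}$, and a triangle $\Delta_e$ bounded by them.
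- For each triangle of $K$ and each $k\in\mathbb Z/3$ it has a 2-cell bounded by $(e_0,k)(e_1,k+1)(e_2,k+2)$.

For a single triangle $T$, the complex $P(T)$ is a torus. Indeed, decompose the sphere by three loops at one point, each surrounding one of three branch points. Then $P(T)$ is the lift of this decomposition to the triple cover.

**Proposition 1.1.** *Let $K$ be a coloured complex with at least one edge whose components are aspherical. Then $P(K)$ is aspherical, and the fundamental group of each component of $K$ embeds in $\pi_1(P(K))$. For each triangle $T$ of $K$, the torus $P(T)$ is a retract of $P(K)$.*

*Proof.* The colouring folds $K$ onto $T$, and this gives the retraction.

The rest is a form of small cancellation over a free product. The complex $P(K)$ is obtained from $K\times\mathbb Z/3$ by identifying each vertex $(u,k)$ with $b_{c(u)+k}$ and attaching the triangles $\Delta_e$. Instead of making these identifications, join $(u,k)$ to $b_{c(u)+k}$ by an edge. We get a homotopy equivalent complex $P'$. In it $\Delta_e$ becomes a 9-gon, three of whose sides are the copies of $e$ in $K\times\mathbb Z/3$.

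In the universal cover $\tilde P'$, collapse to a point each component $\hat K$ of the preimage of $K\times\mathbb Z/3$. The result is a simply connected complex $\mathcal X$ whose 2-cells are hexagons. The link of a collapsed vertex is the 1-skeleton of $\hat K$. The link of a vertex over $b_j$ is the 1-skeleton of $K$. These are simplicial graphs, so their cycles have at least three edges. With regular Euclidean hexagons the link condition holds, and $\mathcal X$ is CAT(0) ([BH], Ch. II.4 and II.5).

Let $x$ be the image of $\hat K$. Send each point $y\neq x$ to the initial direction of the geodesic $[x,y]$. This maps $\tilde P'\setminus\hat K$ continuously to the 1-skeleton of $\hat K$. Near $\hat K$ it is the projection of a mapping cylinder, so it extends to a retraction $\tilde P'\to\hat K$. Hence $\hat K$ is simply connected, which proves the assertion on fundamental groups. Being a cover of an aspherical complex, $\hat K$ is contractible. Therefore $\tilde P'$ is homotopy equivalent to the contractible complex $\mathcal X$. ∎

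**1.3.** Suppose that each edge of the coloured complex $K$ lies in a triangle. Suppose also that $K$ is *flag*: three pairwise adjacent vertices always span a triangle. A *realization* of $K$ is a family $f_e\in V$, indexed by the edges, with the following properties.

- **(R1)** $\operatorname{Re}f_e(o)>0$.
- **(R2)** For each triangle, $f_{e_0}+\omega f_{e_1}+\omega^2f_{e_2}=0$, and these vectors span a positive definite plane.
- **(R3)** If distinct edges $e,e'$ lie in no common triangle, then $\operatorname{Re}(f_e+f_{e'})>0$ on the closed ball.

Since $K$ is flag and coloured, edges that lie pairwise in triangles all lie in one triangle. Thus
$$\text{for each } z\in\overline{\mathbb B},\text{ the edges with }\operatorname{Re}f_e(z)\le0\text{ lie in one triangle.}\tag{1.2}$$

Call a set $S$ of edges *closed* if, together with two edges of a triangle, it contains the third. Then $\{H(f_e)\}_{e\in S}$ is an arrangement, and we denote its triple cover by $W_S$. Let $K_S$ be the subcomplex formed by the edges of $S$, their vertices, and the triangles they bound.

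**Proposition 1.2.** *There is a homotopy equivalence $P(K_S)\to W_S$ that takes the tori $P(T)$ to the tori of the corresponding flats, up to homotopy.*

*Proof.* Let $\sigma$ be the empty set, a single edge of $S$, or the edge set of a triangle of $K_S$. Put
$$\Omega_\sigma=\{z\in\mathbb B:\operatorname{Re}f_e(z)>0\text{ for all }e\in S\setminus\sigma\}.$$
These convex sets contain $o$. They cover $\mathbb B$ by (1.2), and $\Omega_\sigma\cap\Omega_{\sigma'}=\Omega_{\sigma\cap\sigma'}$.

For a triangle $T$ of $K$ write $f_{e_j}=\alpha+\omega^j\beta$, where $\alpha,\beta$ are affine functions with independent linear parts. By (1.2), all other $f_e$ have positive real part on the flat $\alpha=\beta=0$. Near this flat, the points with $\alpha=\varepsilon$, $\beta=-\varepsilon\omega^{-j}$ lie in $H(f_{e_j})\cap\Omega_{\{e_j\}}$. So the corollary of Lemma 1.1 applies to every $\Omega_\sigma$.

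Let $\mu_e$ be the meridian of $H(f_e)$ in $\Omega_{\{e\}}$, based at $o$. For a triangle $T$ of $K_S$, the function $\zeta=\beta/\alpha$ induces a homotopy equivalence from $W_S(\Omega_T)$ to the triple cover $E$ of $\mathbb P^1$ branched at the points $-\omega^{-j}$.

We now identify the images of the meridians. In the $(\alpha,\beta)$-plane, the region where all $\operatorname{Re}(\alpha+\omega^j\beta)$ are positive is convex. It contains both the image of $o$ and the point $(1,0)$. The region obtained by dropping the $j$-th inequality is convex too, and contains the segment from $(1,0)$ to $(1,-\omega^{-j})$. Hence $\zeta$ takes $\mu_{e_j}$ to the loop that runs along the radius from $0$ to $-\omega^{-j}$ and encircles that point. This description is the same for all $T$. So, after reversing all the meridians if necessary, $\zeta$ takes $\mu_{e_0},\mu_{e_1},\mu_{e_2}$ to a standard system of loops with product 1.

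Send the $b_j$ to the three points over $o$, numbered so that the lifts of the meridians go from $b_j$ to $b_{j+1}$. Send the edges $(e,j)$ to these lifts. By the above, the map extends over the 2-cells so that the subcomplex of $P(K_S)$ corresponding to $\sigma$ goes to $W_S(\Omega_\sigma)$ by a homotopy equivalence. The two covers have the same pattern of intersections. By the gluing lemma for homotopy equivalences, the whole map is a homotopy equivalence. ∎

## 2. Aspherical projective manifolds with prescribed subgroups

**2.1.** Let $G$ be the fundamental group of a finite connected aspherical 2-complex. We first choose a convenient triangulation.

We may assume that the complex is that of a presentation in which there is at least one generator and each generator occurs in a relator. Indeed, adding a generator $a'$ and a relator $aa'^{-1}$ does not change the homotopy type. Replace a generator occurring $k$ times by $k$ generators $a_1,\dots,a_k$, one for each occurrence, and add the relators $a_ia_{i+1}^{-1}$. The homotopy type is again unchanged, and each generator now occurs at most three times.

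Triangulate this complex and take the barycentric subdivision $K_0$, coloured by dimension. Each edge of $K_0$ lies in one, two or three triangles. In the link of any vertex, the vertices of degree 3 are pairwise non-adjacent.

Replace each triangle $abc$ of $K_0$ by the other seven faces of an octahedron with pairs of opposite vertices $aa'$, $bb'$, $cc'$. Give opposite vertices the same colour, and call the result $K_1$. The link of each new vertex is a 4-cycle. In the link of an old vertex, each edge has been divided into three. Such a link therefore has degrees at most 3 and girth at least 12, and its vertices of degree 3 are at distance at least 6 from each other.

Finally, let $K$ be obtained by dividing each triangle of $K_1$ into $m^2$ triangles, where $m\ge4$ will be large. A vertex of $K$ is a family $u=(u_p)$ of non-negative integers with sum $m$, indexed by the vertices of $K_1$ and supported on a simplex. We colour it by $\sum u_pc(p)$.

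The complex $K$ is flag. Indeed, three pairwise adjacent vertices lie in the open star of some vertex $p$ of $K_1$. The link of $p$ has no 3-cycles, so they lie in one triangle of $K_1$, where the assertion is clear. Also $K$ is aspherical and $\pi_1(K)=G$.

**Lemma 2.1.** *To the vertices $q$ of the link of an old vertex of $K_1$ one can assign unit vectors $y_q$ in a Euclidean space so that $y_q\cdot y_{q'}=\frac12$ for adjacent vertices and $y_q\cdot y_{q'}<0$ for all other pairs.*

*Proof.* It is enough to find linearly independent vectors with weak inequalities, since their Gram matrix can then be perturbed. We may assume that the link is connected.

Call *centres* its vertices of degree 3, or one arbitrary vertex if there are none. From each centre issue at most three paths, whose next two vertices we call $a_i,b_i$ (omit $b_i$ if the path ends at $a_i$). The trees formed by these paths are disjoint.

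For each centre take, in a separate orthogonal summand, a unit vector $t$ and unit vectors $s_1,s_2,s_3\perp t$ with $s_i\cdot s_j=-\frac13$. These four vectors are independent. Assign
$$t\ \text{ to the centre},\qquad \tfrac12t+\tfrac{\sqrt3}2s_i\ \text{ to }a_i,\qquad \tfrac1{\sqrt3}s_i\ \text{ to }b_i,$$
and assign zero to the remaining vertices. For each edge outside the trees, add to the vectors at both its ends a new orthogonal vector of squared length $\frac12$. All scalar products between distinct vertices are now as required.

The squared lengths are at most 1, and at most $\frac56$ at the $b_i$. Make them equal to 1 by adding a further new orthogonal vector at each vertex where this is needed. In a linear relation the coefficients of the $b_i$ must then vanish. The edge vectors force the coefficients outside the trees to vanish one after another. The remaining vectors are independent. ∎

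**Lemma 2.2.** *There is $\eta\in(0,\frac1{30})$, independent of $m$, with the following property. For each vertex $p$ of $K_1$, the vertices of $K$ in the closed star of $p$ can be mapped to a Euclidean space so that the squared distances $D_p$ satisfy:*

*(a) the three values on the edges of any triangle of $K$ in the star are $(1,1,1)$ or a permutation of $(1-\eta,1-\eta,1+2\eta)$;*

*(b) for distinct non-adjacent vertices, $D_p\ge2+4\eta$ if they have the same colour, and $D_p\ge2+10\eta$ otherwise.*

*Proof.* Choose $\eta<\frac1{30}$ so that all the negative products in Lemma 2.1 are at most $-5\eta$.

Let $p$ be an old vertex. Map $u$ to $\sum u_qy_q$, the sum running over the link. Then (a) holds. The difference of the images of two distinct vertices has the form $y^+-y^-$. Here $y^\pm$ are combinations of the $y_q$ with positive integer coefficients, supported on disjoint, possibly empty, simplices of the link. The squared length of each is of the form $\alpha^2+\alpha\alpha'+\alpha'^2$. By the girth condition, at most one edge joins the two supports. There are three cases.

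- If one support is empty, then $D_p\ge3$, unless the difference is $\pm y_q$.
- If both are non-empty and no edge joins them, then $D_p\ge2+10\eta$.
- If an edge $qq'$ joins them, let $\alpha,\beta\geq1$ be the coefficients of its ends and $\alpha',\beta'\geq0$ the other coefficients. Then
$$D_p\ge(\alpha^2-\alpha\beta+\beta^2)+\alpha'(\alpha+\alpha')+\beta'(\beta+\beta').$$
This is at least 3, unless the difference is $y_q-y_{q'}$.

In the two exceptional situations the vertices are adjacent. This proves (b).

Let $p$ be a new vertex, with link $q_1q_2q_3q_4$. Put $i=u_{q_1}-u_{q_3}$ and $j=u_{q_2}-u_{q_4}$, and map $u$ to
$$\Big(\sqrt{\tfrac12-2\eta}\,(|i|+|j|),\ \sqrt{\tfrac12+\eta}\;i,\ \sqrt{\tfrac12+\eta}\;j\Big).$$
Then (a) holds. Let $(\alpha,\beta,\gamma)$ be the increment of $(|i|+|j|,i,j)$ between two distinct vertices. The number $\alpha^2+\beta^2+\gamma^2$ is even, and it equals 2 only for adjacent vertices. It equals 4 only for the pairs $(\pm1,j)$ and $(i,\pm1)$. These have the same colour, and $D_p=2+4\eta$ for them. In all other cases it is at least 6, and $D_p\ge3-12\eta\ge2+10\eta$. ∎

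**Lemma 2.3.** *Let $\varepsilon>0$. For all large $m$ there are points $x_u\in\mathbb R^{n-1}$, indexed by the vertices of $K$, with $4\le n=O(\log m)$, whose squared distances $D_{uv}$ satisfy the following. The values on any triangle are within $\varepsilon$ of a convex combination of the triples in (a), and the inequalities (b) hold with error at most $\varepsilon$.*

*Proof.* Fix a small $\theta>0$. The Gaussian kernel is positive semi-definite. So there are unit vectors $\Psi_p(u)$, for $u$ in the closed star of $p$, with $\Psi_p(u)\cdot\Psi_p(v)=e^{-\theta D_p(u,v)}$. Put
$$\phi_p(u)=\sqrt{u_p/m},\qquad x_u=(2\theta)^{-1/2}\bigoplus_p\phi_p(u)\Psi_p(u),\qquad A=\sum_p\phi_p(u)\phi_p(v)\le1 .$$
Then
$$D_{uv}=\frac{1-A}\theta+\sum_p\phi_p(u)\phi_p(v)\,\frac{1-e^{-\theta D_p(u,v)}}\theta .$$
If $u,v$ are non-adjacent and $\lambda$ is the bound given by (b), then $D_{uv}\ge(1-e^{-\theta\lambda})/\theta=\lambda-O(\theta)$. If $uv$ is an edge of a triangle with a chosen vertex $u^0$, then $1-A\le1/m$ and
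$$D_{uv}=\sum_p\frac{u^0_p}m\,D_p(u,v)+O(\theta)+O\Big(\frac1{\theta m}\Big).$$
Choose $\theta$ small and then $m$ large.

It remains to lower the dimension. By the Johnson–Lindenstrauss lemma [JL], any $k$ points of a Euclidean space can be mapped to a space of dimension $O(\varepsilon'^{-2}\log k)$ so that all distances change by a factor in $[1-\varepsilon',1+\varepsilon']$. Here $k=O(m^2)$. ∎

**2.2.** Let $F=\mathbb Q(\sqrt2,\omega)$, and let $\mathcal O$ be its ring of integers. Let $\Lambda\subset V$ be the free $\mathcal O$-module of functions with $a\in2^{1/4}\mathcal O$ and all $\ell_j\in\mathcal O$. It is dense in $V$. In its natural basis $h=\sum|\ell_j|^2-\sqrt2\,|a'|^2$. The automorphism $\sigma$ of $F$ that fixes $\omega$ and changes the sign of $\sqrt2$ makes this form positive definite. In particular $h$ is anisotropic on $F\Lambda$.

**Proposition 2.1.** *For suitable $m$ and $n\ge 4$, the complex $K$ has a realization by vectors $f_e\in\Lambda$ such that, for each triangle $\tau$ of $K_1$, the vectors $f_e$ with $e\subset\tau$ generate the $\mathcal O$-module $\Lambda$.*

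*Proof.* Put $\rho=\frac23+\frac\eta6$ and take the points of Lemma 2.3, with $\varepsilon$ small compared with $\eta$. For small $\kappa>0$ set
$$\ell_u=\Big(\sqrt{2\kappa}\,x_u,\ \sqrt{1+\kappa\rho-2\kappa|x_u|^2}\Big)\in\mathbb R^n,\qquad\varphi_u(z)=1-\ell_u\cdot z .$$
Then $h(\varphi_u,\varphi_v)=\kappa(\rho-D_{uv})+O(\kappa^2)$. For $e=(u,v)$ define
$$f_e=\frac{\varphi_u-\omega\varphi_v}{1-\omega}.$$
We have $f_e(o)=1$, and the linear relations in (R2) hold. The other conditions are strict inequalities, so it suffices to check them for the limit of $h/\kappa$ as $\kappa\to0$.

Consider a triangle with vertices $0,1,2$, numbered by colour. Its three vectors span the same space as $\sum\varphi_j$ and $\sum\omega^{-j}\varphi_j$. Put
$$s=D_{12}+D_{20}+D_{01},\qquad t=D_{12}+\omega^{-1}D_{20}+\omega^{-2}D_{01}.$$
The limiting Gram matrix of these two vectors has diagonal entries $9\rho-2s$ and $s$, and an off-diagonal entry of modulus $|t|$. Up to errors $O(\varepsilon)$ we have $s=3$ and $|t|\le3\eta$. Since $9\rho-6=\frac32\eta>3\eta^2$, the matrix is positive definite. This gives (R2).

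For edges $e=(u,v)$ and $e'=(u',v')$, the limit of $3h(f_e+f_{e'},f_e+f_{e'})/\kappa$ is $12\rho-\Sigma$, where
$$\Sigma=D_{uv}+D_{u'v'}+2D_{uu'}+2D_{vv'}+D_{uv'}+D_{vu'} .$$
Suppose that $e\ne e'$ lie in no common triangle. Up to errors $O(\varepsilon)$, and up to symmetry, we have the following cases.

- If $u=u'$, then $v,v'$ have the same colour, and $\Sigma\ge4(1-\eta)+2(2+4\eta)$.
- If $v=u'$, then $u,v'$ have different colours and are non-adjacent, since $K$ is flag. So $\Sigma\ge6(1-\eta)+2+10\eta$.
- If the four vertices are distinct, two of them have the same colour, and $\Sigma\ge7(1-\eta)+2$.

In each case $\Sigma\ge8+4\eta-O(\varepsilon)>12\rho$. So $f_e+f_{e'}$ is a negative vector with value 2 at $o$. This gives (R3).

Now note that
$$f_e=\omega^{-c(u)}(w_u-w_v),\qquad\text{where }w_u=\omega^{c(u)}\varphi_u/(1-\omega).$$
For arbitrary $w_u$ this formula gives the linear relations of (R2), and the remaining conditions are open. So we may move each $w_u$ to any sufficiently near point of $\Lambda$.

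Since $n=O(\log m)$, for large $m$ the interior of each triangle $\tau$ of $K_1$ contains $2(n+1)$ pairwise disjoint edges of $K$. Choose the $w_u$ at the ends of $n+1$ of them so that their vectors $f_e$ are independent. These generate a submodule $\Lambda_\tau$ of finite index. Every coset of $\Lambda_\tau$ is dense in $V$. Hence the other $n+1$ vectors can be made congruent modulo $\Lambda_\tau$ to the elements of a basis of $\Lambda$. ∎

**2.3.** Fix this realization and let $\mathcal A=\{H(f_e)\}$. Fix $r_0$ such that the open ball $U=B(o,r_0)$ meets every flat of $\mathcal A$. For a large integer $N$ put
$$\mathcal V_e=\{f\in\Lambda:\ f\equiv f_e\bmod N\Lambda,\ \ h(f,f)=h(f_e,f_e)\}.$$
Let $\mathcal M$ be the set of hyperplanes $H(f)$ with $f\in\mathcal V_e$ for some $e$. We call $e$ the *type* of such a hyperplane.

Two hyperplanes, given by $f\in\mathcal V_e$ and $f'\in\mathcal V_{e'}$, are *close* if $e\ne e'$ and $h(f,f')=h(f_e,f_{e'})$. A *clique* is a set of pairwise close hyperplanes. A clique is *large* if its types include all the edges of $K$ lying in some triangle of $K_1$.

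**Lemma 2.4.** *(i) Two distinct members of $\mathcal M$ are either close or at distance at least $L$, where $L=L(N)\to\infty$ as $N\to\infty$.*

*(ii) For any clique, some element of $\mathrm U(h)$ takes its defining vectors to the vectors $f_e$ of the same types.*

*(iii) $\mathcal M$ is an arrangement.*

*(iv) Every large clique $J$ lies in a unique clique $J^+$ containing all types.*

*Proof.* The number $x=h(f,f')-h(f_e,f_{e'})$ lies in $N\mathcal O$. By the Cauchy–Schwarz inequality for the conjugate form, $|x^\sigma|$ is bounded independently of $N$. If $x\ne0$, then $|x|\,|x^\sigma|\ge N^2$, and (1.1) shows that the hyperplanes are far apart. If $x=0$ and $e=e'$, then $f-f'$ is isotropic, so $f=f'$. This proves (i). It also shows that types and defining vectors are well defined, and that $\mathcal M$ is locally finite.

Since $h$ is anisotropic, vectors of $\Lambda$ with the same Gram matrix satisfy the same linear relations, and they span non-degenerate subspaces. So (ii) follows from Witt's theorem.

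Hyperplanes with a common point form a clique, and by (1.2) their types lie in one triangle. Given two of them, the relation in (R2) defines a vector of $\Lambda$ of the third type, because its coefficients are units. This proves (iii).

For a large clique, the map sending each $f_e$ to the defining vector of the same type extends to a unique isometry $g$. By Proposition 2.1, $g\Lambda\subset\Lambda$ and $g\equiv1$ modulo $N$. Thus $J^+=g\mathcal A$. It is unique, because the vectors of $J$ span $V$ and so determine any vector close to them. ∎

We take $L$ large compared with $r_0$. A hyperplane of $\mathcal M\setminus\mathcal A$ is far from the member of $\mathcal A$ of the same type, so its distance from $o$ is at least $L-r_0$. In particular it misses $U$.

Call a subset $\mathcal F\subset\mathcal M$ *complete* if it contains $\mathcal A$, is an arrangement, and contains $J^+$ whenever it contains a large clique $J$.

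**2.4.** Here we prove that $W_{\mathcal M}$ is aspherical. The idea is to cut off the cliques one at a time, beginning with the farthest.

For $M\in\mathcal M\setminus\mathcal A$ put $r=d(o,M)$ and introduce the following notation.

- $\mathcal M_M$ is the set of members of $\mathcal M$ at distance at most $r$ from $o$.
- $I_M$ consists of $M$ and the members of $\mathcal M_M$ close to $M$.
- $Q_M$ is the union of the ball $B(o,r-L/3)$ and the $2r_0$-neighbourhoods of the members of $\mathcal M_M\setminus I_M$.

Note that $U\subset Q_M$.

**Lemma 2.5.** *If $N$ is large enough, then for every $M\in\mathcal M\setminus\mathcal A$ the set $I_M$ is a clique, and there are sets $C_M,C'_M$, convex in the same chart and covering $\mathbb B$, such that:*

*(i) $C_M$ misses $M$, and $C'_M$ misses $Q_M$;*

*(ii) every non-empty intersection of members of $I_M$ meets $C'_M$;*

*(iii) the members of $I_M$ that meet $C_M$ have a common point in $C_M\cap C'_M$, and for any intersection of some of them, its point nearest to $o$ lies in $C_M$.*

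*Proof.* Let $p$ be the point of $M$ nearest to $o$, and let $(x|y)_p$ be the Gromov product. Since $\mathbb B$ is hyperbolic, there is a constant $\delta$ such that
$$(x|z)_p\ge\min\{(x|y)_p,(y|z)_p\}-\delta,\qquad(x|y)_p\ge d(p,[x,y])-\delta$$
for all $x,y,z$, and $(y|o)_p\le\delta$ for $y\in M$.

Let $M'\in\mathcal M_M$, and let $y'$ be its point nearest to $o$. Since $d(o,y')\le r$, we have $(y'|o)_p\ge\frac12d(p,M')$. For $y\in M'$ the geodesic $[y,y']$ lies in $M'$. Hence
$$(y|o)_p\ge\tfrac12d(p,M')-2\delta\qquad(y\in M').\tag{2.1}$$
If $M'$ is close to $M$, some $y\in M'$ is within $2r_0$ of $M$. Then (2.1) gives $d(p,M')\le6\delta+4r_0$. So, for large $L$, the set $I_M$ is a clique. If $M'\notin I_M$, then $d(p,M')\ge L$. Together with the triangle inequality for the ball $B(o,r-L/3)$, this gives, for large $L$,
$$(y|o)_p\ge L/3\qquad(y\in Q_M).\tag{2.2}$$

Suppose that the lemma fails for a sequence of hyperplanes $M$ with $N\to\infty$. We may assume that the type $e^*$ of $M$ and the set $S$ of types of $I_M$ are constant. By Lemma 2.4(ii), pass for each $M$ to a chart in which $I_M=\{H(f_e)\}_{e\in S}$.

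We can choose these charts so that $p$ stays in a compact set. Indeed, normalize $\hat p$ to have norm $-1$. By (1.1), its component in the span $V_S$ of the $f_e$, $e\in S$, is bounded. So its component in $V_S^\perp$ has bounded norm. If $V_S^\perp$ is positive definite, that component is bounded. Otherwise its norm is at most $-1$, and $\mathrm U(V_S^\perp)$ moves it into a bounded set.

Pass to a subsequence along which, in these charts, $p$ converges in $\mathbb B$ and $o$ converges to a point $\xi$ of the boundary sphere. By (2.2), the sets $Q_M$ converge uniformly to $\xi$. The nearest point projection to a flat is induced by a linear projection, so it extends continuously to the closed ball. The projection of $\xi$ to $H(f_{e^*})$ is the limit of $p$. Hence $\xi$ is not in the closure of $H(f_{e^*})$.

Choose $t<1$ so that the cap
$$C=\{z\in\mathbb B:\operatorname{Re}\langle z,\xi\rangle>t\}$$
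meets only those $H(f_e)$, $e\in S$, whose closures contain $\xi$. By (1.2) and (R2), these hyperplanes intersect in $\mathbb B$. The closure of their intersection contains $\xi$, so they have a common point in $C$. Choose $t'\in(t,1)$ so that
$$C'=\{z\in\mathbb B:\operatorname{Re}\langle z,\xi\rangle<t'\}$$
contains this point and meets every non-empty intersection of the $H(f_e)$, $e\in S$.

Far along the sequence, $Q_M$ misses $C'$. The projections of $o$ to the intersections in (iii) converge to $\xi$, so they lie in $C$. Thus $C$ and $C'$ have all the required properties, which is a contradiction. ∎

From now on $N$ is fixed and large.

**Corollary.** *Let $J\subset\mathcal M_M$ consist of hyperplanes meeting $C_M$. If they intersect, the point of their intersection nearest to $o$ lies in $C_M$. If $J$ is a large clique, all members of $J^+$ meet $C_M$.*

*Proof.* If $J\subset I_M$, apply (iii). In this case $J$ has at most three members and is not large. Otherwise $C_M$ contains the $2r_0$-neighbourhood of a member of $J$, and both assertions follow. ∎

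For a finite complete $\mathcal F\ne\mathcal A$, choose a member $M$ farthest from $o$. Let $\mathcal F_0$ be the set of members of $\mathcal F$ meeting $C_M$. By the corollary, $\mathcal F_0$ is complete, and
$$\text{for each flat of }\mathcal F_0,\text{ its point nearest to }o\text{ lies in }C_M.\tag{2.3}$$
Since $M\notin\mathcal F_0$, we can argue by induction on the size of $\mathcal F$.

**Proposition 2.2.** *Let $\mathcal F$ be finite and complete. Then $W_{\mathcal F}$ is aspherical, and both $W_{\mathcal F}(U)$ and the tori of the flats are $\pi_1$-injective in it.*

*Proof.* For $\mathcal F=\mathcal A$ this follows from Propositions 1.1 and 1.2 and Lemma 1.1. Otherwise take $M$ and $\mathcal F_0$ as above. Write $C=C_M$, $C'=C'_M$ and $I=I_M\cap\mathcal F$.

By (2.3) and Lemma 1.1,
$$W_{\mathcal F}(C)=W_{\mathcal F_0}(C)\simeq W_{\mathcal F_0}.$$
The induction hypothesis applies to this space, and $U\subset C$.

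The members of $\mathcal F$ meeting $C'$ are exactly those of $I$. If two of them intersect, their flat meets $C'$, so the third hyperplane through it belongs to $I$. Hence the set $S$ of types of $I$ is closed. By Lemmas 1.1 and 2.4(ii) and Proposition 1.2,
$$W_{\mathcal F}(C')\simeq W_I\simeq P(K_S).$$

We claim that the components of $K_S$ are aspherical. If $I$ is large, then $I^+\subset\mathcal F$ is a clique containing $M$. So $I^+=I$ and $K_S=K$. If $I$ is not large, then inside each triangle $\tau$ of $K_1$ some triangle of $K$ is missing from $K_S$. As long as other triangles remain in $\tau$, one of them has an edge interior to $\tau$ in common with a missing one, and can be collapsed through that edge. So $K_S$ collapses to a graph. This proves the claim. By Proposition 1.1, $W_{\mathcal F}(C')$ is aspherical and its tori are $\pi_1$-injective.

By Lemma 2.5(iii) and the corollary of Lemma 1.1, $W_{\mathcal F}(C\cap C')$ is homotopy equivalent to three points, to a point, or to the torus of a flat. In each case its components are aspherical and $\pi_1$-injective on both sides. A graph of aspherical spaces with $\pi_1$-injective attaching maps is aspherical, and its vertex spaces are $\pi_1$-injective [SW]. Every flat meets $C$ or $C'$, so all the assertions follow. ∎

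**Theorem 2.1.** *The manifold $W_{\mathcal M}$ is aspherical, and its fundamental group contains $G$.*

*Proof.* For $r\ge r_0$ let $\mathcal F_r$ be the set of members of $\mathcal M$ that meet $C_M$ for every $M$ with $d(o,M)>r+L$. By Lemma 2.5(i), it contains all hyperplanes meeting $B(o,r)$, and its members are within distance $r+L$ of $o$. So it is finite. It is complete by the corollary of Lemma 2.5. Moreover, $W_{\mathcal F_r}$ and $W_{\mathcal M}$ agree over $B(o,r)$.

The group $G$ embeds in the fundamental group of $W_{\mathcal M}(U)\simeq P(K)$. A loop in this space which contracts in $W_{\mathcal M}$ contracts over some $B(o,r)$, hence in $W_{\mathcal F_r}$. By Proposition 2.2 it is trivial. Thus $G$ embeds in $\pi_1(W_{\mathcal M})$.

Now fix $B=B(o,r)$. Choose $r'>r+L$ so that $B'=B(o,r')$ meets every flat formed by hyperplanes within distance $r+L$ of $o$. We claim that, for every finite complete $\mathcal F$, each sphere of dimension at least 2 in $W_{\mathcal F}(B)$ contracts in $W_{\mathcal F}(B')$.

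If all members of $\mathcal F$ are within $r+L$ of $o$, this follows from Lemma 1.1 and Proposition 2.2. Otherwise take $M$ and $\mathcal F_0$ as before. Then $B\subset C_M$, so the sphere lies in $W_{\mathcal F_0}(B)$. By induction it contracts in $W_{\mathcal F_0}(B')$. By (2.3), every flat of $\mathcal F_0$ meeting $B'$ meets $B'\cap C_M$. By Lemma 1.1, the sphere therefore contracts in
$$W_{\mathcal F_0}(B'\cap C_M)=W_{\mathcal F}(B'\cap C_M)\subset W_{\mathcal F}(B').$$
This proves the claim. Taking $\mathcal F=\mathcal F_{r'}$, we see that every such sphere in $W_{\mathcal M}(B)$ contracts in $W_{\mathcal M}$. Since $r$ is arbitrary, $W_{\mathcal M}$ is aspherical. ∎

**2.5.** It remains to pass to a compact quotient. We use the following theorem of Stover and Toledo [ST].

*Let $Y$ be the quotient of $\mathbb B$ by a torsion-free cocompact congruence arithmetic lattice of simple type, that is, one defined by a Hermitian form over a CM field. Let $R\subset Y$ be a smooth totally geodesic divisor and let $k\ge2$. Then there is a finite unramified cover of $Y$ on which the integral cohomology class of the preimage of $R$ is divisible by $k$.*

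**Theorem 2.2.** *Let $G$ be the fundamental group of a finite aspherical 2-complex. Then there is a smooth connected complex projective variety $X$ with contractible universal cover such that $G$ is isomorphic to a subgroup of $\pi_1(X)$.*

*Proof.* Let $\Gamma$ be the group of isometries of $(\Lambda,h)$ congruent to 1 modulo $N$. It is a torsion-free congruence lattice of simple type, and it is cocompact because $h$ is anisotropic. So $Y=\Gamma\backslash\mathbb B$ is a projective manifold.

The hyperplanes of $\mathcal M$ of a given type are pairwise disjoint and are permuted by $\Gamma$. Their image in $Y$ is therefore a smooth totally geodesic divisor. Apply the theorem just quoted to these finitely many divisors and take a common cover $Y'$. The class of the image $R$ of $\mathcal M$ in $Y'$ is then divisible by 3 in $H^2(Y',\mathbb Z)$. By the Lefschetz theorem on $(1,1)$-classes and the divisibility of $\operatorname{Pic}^0$, it is divisible by 3 in $\operatorname{Pic}Y'$.

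Blow up the triple locus of $R$, which is smooth of codimension 2. The strict transform of $R$ is smooth. It equals the pull-back of $R$ minus three times the exceptional divisor, so it is also divisible by 3 in the Picard group. Let $X$ be a cyclic triple cover branched along it. Then $X$ is smooth, connected and projective.

The pull-back of $X\to Y'$ to $\mathbb B$ is a triple cover with monodromy 1 around every hyperplane of $\mathcal M$. Since $\mathbb B$ is simply connected, this cover is $W_{\mathcal M}$. Thus $W_{\mathcal M}$ is an unramified cover of $X$, and Theorem 2.1 completes the proof. ∎

**Corollary 1.** *Every finitely generated group with a recursive aspherical presentation, in the sense of [Sa], embeds in the fundamental group of an aspherical projective manifold.*

*Proof.* By the main theorem of [Sa], such a group embeds in the fundamental group of a finite aspherical 2-complex. ∎

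**Corollary 2.** *There is an aspherical projective manifold $X$ whose fundamental group has all of the following properties:*

*(i) it is not residually finite;*

*(ii) its word problem is unsolvable;*

*(iii) it has no coarse embedding in Hilbert space, and has infinite asymptotic dimension;*

*(iv) it contains the solvable group $\langle a,t\mid tat^{-1}=a^2\rangle$, so $X$ is not homotopy equivalent to any compact non-positively curved space.*

*Proof.* Each property passes from a finitely generated subgroup to the whole group. Apply Theorem 2.2 to the wedge of four finite aspherical 2-complexes:

- that of $\langle a,t\mid ta^2t^{-1}=a^3\rangle$, which is not residually finite [BS];
- that of Collins and Miller [CM], whose group has unsolvable word problem;
- that of Sapir [Sa], whose group coarsely contains an expander;
- that of the group in (iv).

For the last assertion of (iv), recall that a solvable subgroup of a group acting properly and cocompactly on a CAT(0) space is virtually abelian ([BH], Ch. II.7). ∎

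*Remark 2.1.* The group in (iv) is a group of triangular $2\times2$ matrices which is not virtually nilpotent. So the restrictions on solvable Kähler groups recalled in the introduction do not pass to subgroups, even for aspherical manifolds.

*Remark 2.2.* The dimension of $X$ given by our proof is large and depends on $G$. We do not know whether $X$ can be taken to be a surface, or whether Theorem 2.2 holds for groups with a finite classifying space of dimension greater than two.
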